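\documentclass[11pt,twoside]{article}

\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=32mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{examples}[theorem]{Examples}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}

\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\Cx{\mathbb{C}}
\newcommand\bP{\mathbb{P}}
\newcommand\vv{\mathbb{V}}
\newcommand\ww{\mathbb{W}}
\newcommand\uu{\mathbb{U}}
\renewcommand\H{\mathrm{H}}
\newcommand\z{\mathrm{Z}}
\newcommand\sO{\mathscr{O}}
\newcommand\sI{\mathscr{I}}
\newcommand\sL{\mathscr{L}}
\newcommand\cU{\mathcal{U}}
\newcommand\cW{\mathcal{W}}
\newcommand\fa{\mathfrak{a}}
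\newcommand\fd{\mathfrak{d}}
\newcommand\ten{\otimes}
\newcommand\by{\times}
\newcommand\pr{\mathrm{pr}}
\newcommand\id{\mathrm{id}}
\newcommand\SU{\mathrm{SU}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\title{A non-abelian Castelnuovo--de Franchis inequality\\ for compact K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a compact K\"ahler manifold $X$ of dimension $n$ has a fibration over a base of smaller dimension which accounts for the first cohomology of every complex local system $\vv$, up to an error of at most $c_n(1+\vol(X)^{1/n})\rk\vv$. Here $\vol(X)$ is the volume of the canonical bundle and $c_n$ depends only on $n$. The order of growth is optimal in both rank and volume. The proof applies the Hodge index theorem for pluriharmonic bundles on a blow-up of the product of $X$ with a curve. We deduce bounds for tangent spaces of the moduli stacks of non-abelian Hodge theory, restrictions on homotopy types of K\"ahler surfaces, and a power saving for twisted first cohomology of arbitrary torsion-free cocompact lattices in $\SU(n,1)$.
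\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

In \cite{Pri}, Pridham studied the moduli stack of pluriharmonic bundles on a compact K\"ahler manifold $X$, together with the relative Malcev homotopy types lying over it. The tangent spaces of this stack, and the generators of the associated pro-unipotent fundamental groups, are given by groups $\H^1(X,\vv)$ for semisimple local systems $\vv$. Non-abelian Hodge theory (\cite{Sim}, \cite{GM}) puts a great deal of structure on these groups. This paper is about how large they can be.

The expectation is that large first cohomology should come from a fibration. For constant coefficients, this goes back to Castelnuovo and de Franchis, whose inequality $p_g\ge 2q-3$ holds for surfaces with no pencil of genus at least $2$. It has higher-dimensional extensions in \cite{Cat}, \cite{PP} and \cite{LP}. For local systems of rank one, positive-dimensional families with non-zero $\H^1$ come from curves (\cite{GL}, \cite{Bea}), and Gromov proved a similar statement for $L^2$-cohomology (\cite{Gro}, \cite{ABR}). For an individual local system of arbitrary rank, the standard estimate is obtained by restricting to a curve. When $K_X$ is ample, it bounds $h^1(X,\vv):=\dim\H^1(X,\vv)$ by a multiple of $K_X^n\cdot\rk\vv$, where $n=\dim X$. This is of the right order for local systems pulled back from curves.

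We show that the volume $\vol(X)$ of $K_X$ can be replaced by its $n$th root, once local systems coming from lower dimensions are set aside. There is a single meromorphic fibration $X\dashrightarrow B$, with $\dim B<n$, such that every irreducible complex local system $\vv$ which is non-trivial on the general fibre satisfies
$$
h^1(X,\vv)\le c_n\bigl(1+\vol(X)^{1/n}\bigr)\rk\vv .
$$
For arbitrary $\vv$, the same quantity bounds the rank of restriction to the general fibre (Theorem \ref{main}). The constant $c_n$ is explicit, and nothing is assumed about $\pi_1X$ or about the monodromy. Neither the exponent $1/n$ nor the linear dependence on the rank can be improved (Examples \ref{sharp}).

When $K_X$ is nef and big, it follows that an irreducible local system of Shafarevich dimension $d\ge 1$ obeys such a bound with exponent $1/d$ (Corollary \ref{shaf}). For surfaces, we obtain a restriction on homotopy types: an irreducible local system which does not come from an orbifold curve has $h^1/\rk$ at most of the order of the square root of the Euler characteristic (Corollary \ref{surf}). For torsion-free cocompact lattices in $\SU(n,1)$ and non-trivial algebraic coefficients, the fibration contributes nothing, so the bound is unconditional (Corollary \ref{ball}).

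The model for the proof is the Hodge index theorem on the square of a curve. If $\vv$ is a non-trivial irreducible local system on a curve of genus $g$, then comparing the diagonal with its middle K\"unneth component gives $h^1\le(2g-2)\rk\vv$. In higher dimensions, we use the graph $\Delta\subset X\by Y$ of a curve $Y\subset X$. If $\vol(X)$ is large, then there are linear systems with high multiplicity along $\Delta$, and the index theorem for their moving parts produces the saving. We have no control over the base loci of these systems. The main step (Proposition \ref{test}) constructs a divisor over $\Delta$ whose self-intersection is bounded independently of the base locus.

Several of the ingredients are borrowed. The treatment of constant coefficients adapts the divisors used by Mumford and Vojta on products of curves (\cite{Mum}, \cite{Voj}). The differentiation argument of Section \ref{small} is that of Ein, K\"uchle and Lazarsfeld (\cite{EKL}), and induction through log canonical centres follows Tsuji, Hacon--McKernan and Takayama (\cite{HM}, \cite{Tak}). The passage from a covering family to a fibration is modelled on \cite{Cam1} and \cite{Kol1}. The class of a diagonal also plays the central role in \cite{OAI} \S 3, where it is used to find zero in the spectrum of an infinite cover.

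Section \ref{index} sets out the Hodge theory we need. In Section \ref{graph} we construct the divisor over $\Delta$, and in Section \ref{ineq} we use it to bound $h^1(X,\vv)$ in terms of multiplicities of divisors at a very general point. Section \ref{small} shows that if these multiplicities are too large, then $X$ is covered by subvarieties of controlled volume. The fibration is assembled in Section \ref{fib}, and Section \ref{apps} contains the applications.

All manifolds are connected, all varieties are irreducible and defined over $\Cx$, and all local systems have finite rank. A point is very general if it lies outside a countable union of proper closed subvarieties. We write $\vol(X)=\limsup_m n!\,h^0(X,mK_X)/m^n$, which is positive precisely when $X$ is of general type.

\section{The index theorem for pluriharmonic bundles}\label{index}

Fix a compact K\"ahler manifold $Z$ of dimension $N$, and a real local system $\ww$ on $Z$. We write $\nabla$ for the flat connections on $\ww$ and on its dual $\ww^{\vee}$. The wedge product combined with the duality pairing is denoted by $\langle\alpha\wedge\beta\rangle$.

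\begin{definition}
Let $J$ be the real operator acting on $(p,q)$-forms as $i^{q-p}$. Given a Euclidean metric on the $\mathcal{C}^{\infty}$ bundle underlying $\ww$, let
$$
\sigma: A^*(Z,\ww)\to A^*(Z,\ww^{\vee})
$$
be the combination of $J$ with the isomorphism given by the metric, and set $\nabla^c:=\sigma^{-1}\nabla\sigma$. The metric is pluriharmonic if $\nabla\nabla^c+\nabla^c\nabla=0$.
\end{definition}

The operator $\sigma$ corresponds to the operator $a\mapsto a^c$ of \cite{Pri} \S 5. It commutes with holomorphic pullbacks and with products, and $\sigma^2=(-1)^k$ on $k$-forms.

We will use the following facts from \cite{Cor} and \cite{Sim} \S\S 1--2. Every semisimple local system on $Z$ has a pluriharmonic metric. Pluriharmonic metrics are preserved by duals, tensor products and holomorphic pullbacks. For such a metric and any K\"ahler form $\omega$, the Laplacians of $\nabla$ and $\nabla^c$ are equal, and commute with multiplication by $\omega$.

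For the rest of this section, $\ww$ is equipped with a pluriharmonic metric.

\begin{lemma}\label{sigma}
There is a unique map $\sigma:\H^*(Z,\ww)\to\H^*(Z,\ww^{\vee})$ such that $\sigma[\alpha]=[\sigma\alpha]$ for every current $\alpha$ for which both $\alpha$ and $\sigma\alpha$ are closed.
\end{lemma}
\begin{proof}
Choose a K\"ahler form. Since $\sigma$ is an isometry taking $\nabla^c$ to $\nabla$, it intertwines the Laplacians of $\ww$ and $\ww^{\vee}$. It thus commutes with harmonic projection, on currents as well as on forms. Its action on harmonic forms therefore has the required property, and is the only possible choice.
\end{proof}

\begin{lemma}\label{hodgeindex}
Assume that $N\ge2$ and $\H^0(Z,\ww^{\vee})=0$, and let $\theta$ be a limit of K\"ahler classes. Then
$$
Q(\alpha,\beta):=\int_Z\langle\alpha\wedge\sigma\beta\rangle\wedge\theta^{N-2}
$$
is a symmetric negative semidefinite form on $\H^2(Z,\ww)$.
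\end{lemma}
\begin{proof}
By continuity, we may take $\theta$ to be the class of a K\"ahler form $\omega$. If $\beta$ is a harmonic $2$-form, then $\omega^{N-1}\wedge\beta$ is harmonic. It vanishes, because $\H^{2N}(Z,\ww)$ is dual to $\H^0(Z,\ww^{\vee})$. Thus $\beta$ is primitive, so $*\beta=-J\beta\wedge\omega^{N-2}/(N-2)!$. This makes $Q$ a negative multiple of the $L^2$ inner product.
\end{proof}

\section{Divisors over the graph of a curve}\label{graph}

Let $X$ be a smooth projective variety of dimension $n\ge2$ which is not uniruled.

\begin{definition}
Given a nef and big $\Q$-divisor $L$ on $X$, say that $T\in\R$ is a multiplicity bound for $L$ if, for very general $x\in X$, every effective $\Q$-divisor numerically equivalent to $L$ has multiplicity at most $T$ at $x$.
\end{definition}

Counting sections and jets shows that any multiplicity bound satisfies $T^n\ge L^n$.

Fix an ample divisor $L$ with a rational multiplicity bound $T$. After multiplying both by a large integer, we may assume that $L$ is very ample. By Miyaoka's generic semipositivity theorem (\cite{Miy}), we may also assume that $\Omega_X|_Y$ is nef when $Y$ is the intersection of $n-1$ general members of $|L|$. Choose such a smooth curve $Y$ so that the multiplicity bound holds at very general points of $Y$, and set
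$$
v:=L^n=L\cdot Y,\qquad \mu:=K_X\cdot L^{n-1}=\deg\Omega_X|_Y,\qquad A:=v+T\mu .
$$

\begin{definition}
Let $\Delta\subset X\by Y$ be the graph of the inclusion of $Y$, with ideal sheaf $\sI$. Write $F$ for the class of a fibre $X\by\{y\}$, and continue to write $L$ for $\pr_1^*L$. We use the same symbols for pullbacks to blow-ups of $X\by Y$.
\end{definition}

Restriction to the fibres identifies $\sI^j/\sI^{j+1}$ with $S^j\Omega_X|_Y$. A section $s$ of a line bundle $\sL$ which vanishes to order exactly $j$ along $\Delta$ thus has a non-zero leading term in $\H^0(Y,S^j\Omega_X|_Y\ten\sL|_{\Delta})$. Its value at $y$ is the degree $j$ part of the Taylor series of $s|_{X\by\{y\}}$ at $y$.

\begin{lemma}\label{leading}
Let $\sL$ be a line bundle on $X\by Y$ which is numerically equivalent to $kL$ on the fibres over $Y$, with $k>0$. If a non-zero section of $\sL$ has order $j$ along $\Delta$, then $j\le kT$. Its leading term has at most $j\mu+\deg\sL|_{\Delta}$ zeros, counted with multiplicity; in particular, this number is non-negative.
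\end{lemma}
\begin{proof}
For very general $y\in Y$, the section cuts out a divisor on $X\by\{y\}$ with multiplicity $j$ at $y$, so $j\le kT$. Since $\Omega_X|_Y$ is nef of degree $\mu$, its subsheaves have slope at most $\mu$. Subsheaves of $S^j\Omega_X|_Y$ then have slope at most $j\mu$, and we apply this to the line subbundle spanned by the leading term.
\end{proof}

\begin{proposition}\label{test}
For all sufficiently large and divisible $k$, there are a smooth projective variety $Z$ with a birational morphism to $X\by Y$, a nef divisor class $\theta$ on $Z$, and an effective divisor $D$ on $Z$ whose components are smooth and map into $\Delta$, such that
\begin{enumerate}
\item the class $k(L+AF)-\theta$ is effective;
\item $D\cdot F\cdot\theta^{n-1}\ge vk^n+O(k^{n-1})$;
\item $-D^2\cdot\theta^{n-1}\le(6\cdot n!)^{n+1}\,T^nA\,k^{n+1}$.
\end{enumerate}
\end{proposition}
\begin{proof}
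Take $k$ with $kT$ integral, and let $\sL:=\sO(kL+kAF)$. Then
$$
h^0(\sL)=\frac{vA}{n!}k^{n+1}+O(k^n),\qquad \deg\sL|_{\Delta}=k(v+A).
$$
Set $H_j:=\H^0(\sL\ten\sI^j)$, which is zero for $j>kT$ by Lemma \ref{leading}. The leading terms of elements of $H_j\setminus H_{j+1}$ generically span a subbundle of $S^j\Omega_X|_Y\ten\sL|_{\Delta}$, of rank $\rho_j$ say. Each has at most $kT\mu+k(v+A)=2kA$ zeros. Taking jets at one point of $Y$ therefore shows that $\dim H_j/H_{j+1}\le\rho_j(2kA+1)$. We may thus fix $j\le kT$ for which
\begin{equation}\label{rho}
\rho_j\ge\frac{h^0(\sL)}{(kT+1)(2kA+1)}=\frac{v}{2\cdot n!\,T}\,k^{n-1}+O(k^{n-2}).
\end{equation}

Let $\fa$ be the base ideal of $H_j$, and set $m:=4\cdot n!\,Tk$. Take $Z$ to be a common log resolution of the three ideals $\sI$, $\fa$ and $\fa+\sI^m$, and write
$$
\sI\sO_Z=\sO(-E),\qquad \fa\sO_Z=\sO(-P),\qquad(\fa+\sI^m)\sO_Z=\sO(-M).
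$$
Define effective divisors $D:=mE-M$ and $D':=P-M$. Both $D$ and $M$ are supported in $E$. Since $\sO(-D)+\sO(-D')=\sO_Z$, the supports of $D$ and $D'$ are disjoint. Now set
$$
\alpha:=k(L+AF),\qquad\theta:=\alpha-P,\qquad\beta:=\alpha-mE,\qquad\gamma:=\alpha-M,
$$
so $\gamma=\beta+D=\theta+D'$. The class $\theta$ is generated by the sections $H_j$, hence nef, and (1) holds.

To prove (2), first observe that $\alpha$, $\theta$ and $F$ are nef, with $\alpha-\theta$ effective. Hence
$$
M\cdot F\cdot\theta^{n-1}\le P\cdot F\cdot\theta^{n-1}\le\alpha\cdot F\cdot\theta^{n-1}\le\alpha^n\cdot F=vk^n .
$$
Let $E_0$ be the component of $E$ which is birational to the exceptional divisor of the blow-up of $\Delta$. The general fibre of $E_0\to Y$ is birational to $\bP^{n-1}$. On it, the morphism defined by $H_j$ is given by a $\rho_j$-dimensional space of forms of degree $j$. The image is a non-degenerate subvariety of $\bP^{\rho_j-1}$, so if it has dimension $e$, then its degree lies between $\rho_j-e$ and $j^e$. For large $k$, (\ref{rho}) forces $e=n-1$. Therefore
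$$
E\cdot F\cdot\theta^{n-1}\ge E_0\cdot F\cdot\theta^{n-1}\ge\rho_j-n+1,
$$
and $D\cdot F\cdot\theta^{n-1}\ge m(\rho_j-n+1)-vk^n$. By (\ref{rho}) and the choice of $m$, this gives (2).

For (3), we claim that $\alpha$, $\beta$ and $\gamma$ are all nef on the support of $E$. On that set, $-E$ is the pullback of the tautological class on $\bP(\Omega_X|_Y)$, which is nef, and this deals with $\beta$. Now take a curve $C$ in the support of $E$. If $C$ is not contained in $D$, then $\gamma\cdot C\ge\beta\cdot C\ge0$. If it is contained in $D$, then it misses $D'$, so $\gamma\cdot C=\theta\cdot C\ge0$. This proves the claim.

The classes $\theta$ and $\gamma$ agree on the support of $D$, and $D=\gamma-\beta$. The claim thus gives
$$
-D^2\cdot\theta^{n-1}=D\cdot\gamma^{n-1}\cdot(\beta-\gamma)\le\sum_{i=0}^nD\cdot\gamma^i\cdot\beta^{n-i}=\gamma^{n+1}-\beta^{n+1}.
$$
Similarly, $\alpha^{n+1}-\gamma^{n+1}=\sum_iM\cdot\alpha^i\cdot\gamma^{n-i}\ge0$, so
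$$
-D^2\cdot\theta^{n-1}\le\alpha^{n+1}-\beta^{n+1}.
$$
The right-hand side does not involve $\fa$, and can be computed on the blow-up of $\Delta$. If $\xi$ is the tautological class on the exceptional divisor, then $\xi^{n-1}\cdot F=1$ and $\xi^n=\mu$, while $\alpha$ restricts to $k(v+A)F$. Thus
\begin{eqnarray*}
\alpha^{n+1}-\beta^{n+1}&=&m^n\bigl((n+1)k(v+A)+m\mu\bigr)\\
&=&(4\cdot n!\,T)^n\bigl((n+1)(2v+T\mu)+4\cdot n!\,T\mu\bigr)k^{n+1}.
\end{eqnarray*}
Since $n+1\le2\cdot n!$, the last bracket is at most $6\cdot n!\,A$, which proves (3).
\end{proof}

\begin{remark}
The obvious candidates for $D$ are $E$ and $P$. The number $E^2\cdot\theta^{n-1}$ depends on the order of contact of the base scheme with $\Delta$, while $P$ need not lie over $\Delta$. Introducing the ideal $\fa+\sI^m$ avoids both problems.
\end{remark}

\section{The multiplicity inequality}\label{ineq}

Keep the notation of Section \ref{graph}. Let $\vv$ be a semisimple real local system of rank $r$ on $X$, with a pluriharmonic metric, and set $b:=h^1(X,\vv)$. Choose a K\"ahler form in the class $L$. On harmonic $1$-forms, the pairing
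$$
(e,e'):=\int_X\langle e\wedge\sigma e'\rangle\wedge L^{n-1}=\int_Y\langle e\wedge\sigma e'\rangle
$$
is a positive multiple of the $L^2$ inner product.

\begin{definition}
Let $e_1,\ldots,e_b$ be an orthonormal basis for this pairing, and write $f_i:=\sigma e_i$. On $X\by Y$, let $\ww:=\pr_1^*\vv\ten\pr_2^*\vv^{\vee}$, with the induced pluriharmonic metric. Define
$$
\kappa:=\sum_i\pr_1^*e_i\wedge\pr_2^*f_i\in A^2(X\by Y,\ww),\qquad\eta:=\sum_i\langle e_i\wedge f_i\rangle\in A^2(X,\R).
$$
\end{definition}

Note that $\ww|_{\Delta}$ is the local system of endomorphisms of $\vv|_Y$. It has a flat section $\id$, which the metric sends to the flat section $\tr$ of $\ww^{\vee}|_{\Delta}$.

\begin{lemma}\label{kappa}
The form $\eta$ is closed and semipositive of type $(1,1)$, with $\eta\cdot L^{n-1}=b$. The forms $\kappa$ and $\sigma\kappa$ are closed, and
$$
\int_{\Delta}\tr\kappa=b,\qquad[\langle\kappa\wedge\sigma\kappa\rangle]=-\pr_1^*[\eta]\cdot F .
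$$
\end{lemma}
\begin{proof}
In a local orthonormal frame, $\eta$ is a sum of terms $a\wedge Ja$ for real $1$-forms $a$, and these are semipositive of type $(1,1)$. The forms $e_i$ and $f_i$ are closed, and $\sigma f_i=-e_i$, so $\sigma\kappa=-\sum_i\pr_1^*f_i\wedge\pr_2^*e_i$. We have $\tr\kappa|_{\Delta}=\eta|_Y$, which has integral $b$. Finally,
$$
\langle\kappa\wedge\sigma\kappa\rangle=-\sum_{i,j}\pr_1^*\langle e_i\wedge f_j\rangle\wedge\pr_2^*\langle e_j\wedge f_i\rangle,
$$
in which the second factor has class $F$ if $i=j$, and $0$ otherwise.
\end{proof}

\begin{proposition}\label{nontriv}
If $\H^0(X,\vv)=0$, then $b\le(6\cdot n!)^{n+1}\,T^nA\,r/v^2$.
\end{proposition}
\begin{proof}
Take $Z,\theta$ and $D=\sum d_iD_i$ from Proposition \ref{test}, and pull $\ww$, $\kappa$ and $\eta$ back to $Z$. Semisimplicity gives $\H^0(X,\vv^{\vee})=0$, so $\H^0(Z,\ww^{\vee})=0$. The form $Q$ of Lemma \ref{hodgeindex} is therefore negative semidefinite.

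Since $D$ lies over $\Delta$, we have a closed $\ww$-valued current $\delta:=\sum d_i[D_i]\ten\id$. It has type $(1,1)$, so $\sigma\delta=\sum d_i[D_i]\ten\tr$, which is also closed. By Lemma \ref{sigma}, we may use the representatives $\sigma\kappa$ and $\sigma\delta$ to calculate $Q$.

On each $D_i$, the form $\tr\kappa$ is pulled back from $\Delta\cong Y$, so it has class $bF$. Thus
$$
Q(\kappa,\delta)=b\;D\cdot F\cdot\theta^{n-1}.
$$
The section $\id$ extends to a flat section on the preimage of a tubular neighbourhood of $\Delta$. Hence $\delta$ is cohomologous to $\tau\ten\id$, for a Thom form $\tau$ of $D$ supported in that preimage, and
$$
Q(\delta,\delta)=r\;D^2\cdot\theta^{n-1}.
$$
The classes $\eta$, $F$, $\theta$ and $L+AF$ are limits of K\"ahler classes, so Lemma \ref{kappa} and Proposition \ref{test}(1) give
$$
-Q(\kappa,\kappa)=\eta\cdot F\cdot\theta^{n-1}\le k^{n-1}\,\eta\cdot F\cdot(L+AF)^{n-1}=k^{n-1}b .
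$$

We now substitute these in the Cauchy--Schwarz inequality $Q(\kappa,\delta)^2\le Q(\kappa,\kappa)Q(\delta,\delta)$. By Proposition \ref{test}(2) and (3),
$$
b^2\bigl(vk^n+O(k^{n-1})\bigr)^2\le b\,r\,(6\cdot n!)^{n+1}\,T^nA\,k^{2n},
$$
and the result follows on letting $k\to\infty$.
\end{proof}

For constant coefficients, $Q$ has a positive direction. To compensate, $\kappa$ is then the class of a divisor, so we may argue in the manner of \cite{Mum} and \cite{Voj}.

\begin{proposition}\label{triv}
If $\vv=\R$, then $b\le2nA/v$.
\end{proposition}
\begin{proof}
The form $\kappa$ does not depend on the choice of orthonormal basis. Using the basis $\{f_i\}$ shows that $J\kappa=\kappa$, so $\kappa$ has type $(1,1)$. Its class is rational, because $\sum e_i\ten f_i$ is the inverse of the rational symplectic form $\int_Y e\wedge e'$ on $\H^1(X,\R)$. Thus
$$
\zeta:=L-\frac{v}{n}\kappa+cF
$$
is the class of a $\Q$-divisor for all $c\in\Q$. For degree reasons, $\kappa\cdot F$, $\kappa\cdot L^n$ and $\kappa^3$ vanish, while $\kappa^2\cdot L^{n-1}=-b$ by Lemma \ref{kappa}. Hence
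$$
\zeta^{n+1}=(n+1)v\Bigl(c-\frac{vb}{2n}\Bigr),\qquad\zeta\cdot\Delta=v-\frac{vb}{n}+c .
$$

Take $c>vb/2n$. On the fibres over $Y$, $\zeta$ is numerically equivalent to $L$, so it is relatively ample. For large and divisible $k$, we thus have $\H^i(X\by Y,k\zeta)=0$ for $i\ge2$, and $h^0(k\zeta)\ge\chi(k\zeta)>0$. Lemma \ref{leading} then implies that $T\mu+\zeta\cdot\Delta\ge0$. Letting $c$ tend to $vb/2n$ gives $A\ge vb/2n$.
\end{proof}

\begin{theorem}\label{multineq}
Let $X$ be a smooth projective variety of dimension $n\ge2$ which is not uniruled, and let $L$ be a nef and big $\Q$-divisor with multiplicity bound $T$. Then every complex local system $\vv$ on $X$ satisfies
$$
h^1(X,\vv)\le(6\cdot n!)^{n+1}\,\frac{T^n}{L^n}\Bigl(1+T\,\frac{K_X\cdot L^{n-1}}{L^n}\Bigr)\rk\vv .
$$
\end{theorem}
\begin{proof}
Choose an ample $\Q$-divisor $H$ with $L-H$ effective. Then $(1+\varepsilon)T$ is a multiplicity bound for $L+\varepsilon H$, so by continuity we may assume that $L$ is ample and $T$ is rational. The inequality is unchanged on rescaling $(L,T)$, which puts us in the setting of Section \ref{graph}.

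Since $h^1$ is subadditive in short exact sequences, we may assume that $\vv$ is irreducible. If it is non-trivial, apply Proposition \ref{nontriv} to the underlying real local system, for which both $h^1$ and the rank are doubled. If it is trivial, apply Proposition \ref{triv}, recalling that $T^n\ge L^n$.
\end{proof}

\section{Subvarieties of small volume}\label{small}

Let $X$ be a smooth projective variety of general type, of dimension $n$, and set $\lambda:=\vol(X)^{1/n}$. By \cite{BCHM}, $X$ has a canonical model $X_0$. This is a normal projective variety with canonical singularities, whose canonical $\Q$-divisor $K_0$ is ample, with $K_0^n=\lambda^n$. For any variety $W$, we write $\tilde{W}$ for a resolution of singularities.

We will need Kawamata's subadjunction theorem, in the following form (\cite{Kaw}; see \cite{FH} for arbitrary centres). Let $\Theta$ be an effective $\Q$-Cartier $\Q$-divisor on $X_0$, and let $W$ be a log canonical centre of $(X_0,\Theta)$, so the pair is log canonical at the generic point of $W$. Then for any ample $\Q$-divisor $H$ on the normalisation $W^{\nu}$, the divisor $(K_0+\Theta)|_{W^{\nu}}+H-K_{W^{\nu}}$ is $\Q$-linearly equivalent to an effective $\Q$-divisor. If $\Theta\sim_{\Q}tK_0$ and $d=\dim W$, it follows that
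\begin{equation}\label{subadj}
\vol(\tilde{W})\le(1+t)^d\,K_0^d\cdot W .
\end{equation}

\begin{lemma}\label{gap}
Take positive integers $k,j$, with $kK_0$ Cartier and $j>n\lambda k$. Assume that at every smooth point of $X_0$, some non-zero section of $kK_0$ has multiplicity at least $j$. Then a general point of $X_0$ lies on a subvariety $W$ of dimension $d$, with $0<d<n$ and $\vol(\tilde{W})^{1/d}\le\lambda+n$.
\end{lemma}
\begin{proof}
We begin with the differentiation argument of \cite{EKL}. There are a smooth affine open subset $U\subset X_0$ with \'etale co-ordinates, and a non-zero element $s\in\H^0(X_0,kK_0)\ten\sO(U)$, such that $s_x$ has multiplicity at least $j$ at $x$ for all $x\in U$. Let $\Sigma_i\subset X_0\by U$ be the common zero locus of the derivatives of $s$ along $U$ of order at most $i$. These are decreasing proper closed subsets, and $\Sigma_{j-1}$ contains the diagonal.

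Set $a:=\lfloor(j-1)/n\rfloor$, so $a+1\ge j/n>\lambda k$. Choose nested irreducible components of $\Sigma_{na}\subset\cdots\subset\Sigma_a\subset\Sigma_0$ containing the diagonal. There are $n+1$ of these, with dimensions between $n$ and $2n-1$, so two consecutive ones coincide. We thus have a component $\cW$ of some $\Sigma_{ia}$ which contains the diagonal and lies in $\Sigma_{(i+1)a}$.

Let $s'$ be one of the derivatives defining $\Sigma_{ia}$. Its own derivatives along $U$ of order at most $a$ vanish on $\cW$. Since $\cW$ dominates $X_0$, the directions along $U$ span its normal space at a general point. By Taylor's formula, $s'$ has multiplicity at least $a+1$ along $\cW$.

Take a general point $x\in U$, and let $W$ be a component of $\cW_x$ containing $x$, of dimension $d<n$. The sections $s'_x$ span a linear system $\fd\subset|kK_0|$. Then $W$ is an irreducible component of the base locus of $\fd$, and all members of $\fd$ have multiplicity at least $a+1$ along $W$.

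Now intersect $n-d$ general members of $\fd$ in turn, at each stage discarding the components which do not contain $W$. The intersections are proper, since a subvariety strictly containing $W$ cannot lie in the base locus. Each stage multiplies the multiplicity along $W$ by at least $a+1$, and the $K_0$-degree by at most $k$. Hence
$$
K_0^d\cdot W\le\Bigl(\frac{k}{a+1}\Bigr)^{n-d}\lambda^n<\lambda^d .
$$
In particular, $d>0$.

Let $c$ be the log canonical threshold of the base ideal of $\fd$ at the generic point of $W$. Blowing up $W$ shows that $c\le(n-d)/(a+1)$, so $ck\le n/\lambda$. For an integer $p>c$, let $\Theta$ be $c/p$ times the sum of $p$ general members of $\fd$. Then $W$ is a log canonical centre of $(X_0,\Theta)$, and $\Theta\sim_{\Q}ckK_0$. By (\ref{subadj}), $\vol(\tilde{W})^{1/d}\le(1+n/\lambda)\lambda$.
\end{proof}

\begin{proposition}\label{cover}
Set $a_n:=(6n\cdot n!)^{n+1}$. Given a countable union $\Xi$ of proper closed subvarieties of $X$, there is a closed subvariety $W\subset X$ of positive dimension, not contained in $\Xi$, such that
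$$
h^1(\tilde{W},\vv)\le a_n(1+\lambda)\rk\vv
$$
for all complex local systems $\vv$ on $\tilde{W}$.
\end{proposition}
\begin{proof}
We use induction on $n$. For a curve of genus $g$, take $W=X$, noting that $h^1(X,\vv)\le2g\rk\vv$ and $2g=\lambda+2$.

For $n\ge2$, the statement is birationally invariant, since we are free to enlarge $\Xi$. We may thus assume that there is a morphism $X\to X_0$. Let $L$ be the pullback of $K_0$. Since $K_X-L$ is exceptional, $K_X\cdot L^{n-1}=L^n=\lambda^n$. If $n\lambda$ is a multiplicity bound for $L$, then Theorem \ref{multineq} allows us to take $W=X$.

Assume that it is not. If an effective $\Q$-divisor $D$ is numerically equivalent to $L$, then $L-(1-\varepsilon)D$ is big for all $\varepsilon>0$. Thus wherever $D$ has multiplicity greater than $n\lambda$, so does some effective divisor $\Q$-linearly equivalent to $L$. For fixed $k$ and $j$, the smooth points of $X_0$ at which a non-zero section of $kK_0$ has multiplicity at least $j$ form a closed subset of the smooth locus. One of these subsets, with $j>n\lambda k$, must therefore be the whole smooth locus.

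Lemma \ref{gap} now gives a subvariety $W_1$ of dimension $0<d<n$ through a very general point, with $\vol(\tilde{W}_1)^{1/d}\le\lambda+n$. Subvarieties through a very general point are of general type, so the inductive hypothesis applies to $\tilde{W}_1$. We apply it to the union of the preimage of $\Xi$ and the exceptional locus, and observe that $a_d(1+\lambda+n)\le a_n(1+\lambda)$.
\end{proof}

\section{The fibration}\label{fib}

By a fibration $f:X\dashrightarrow B$ of a compact K\"ahler manifold, we mean a dominant meromorphic map to a compact complex manifold, with irreducible general fibre. We write $G$ for a smooth fibre of a resolution of $f$. The image of $\pi_1G$ in $\pi_1X$ is a normal subgroup, by the homotopy exact sequence over the smooth locus.

\begin{definition}
Let $X$ be a smooth projective variety. For a closed subvariety $W$, let $\Pi_W$ be the image of $\pi_1\tilde{W}$ in $\pi_1X$, defined up to conjugacy. Say that $W$ is $a$-small if a finite index subgroup of $\Pi_W$ is contained in a subgroup $H\subset\pi_1X$ whose spaces of cocycles satisfy
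$$
\dim\z^1(H,V)\le a\dim V
$$
for all finite-dimensional complex representations $V$ of $\pi_1X$.
\end{definition}

In characteristic $0$, restriction to a subgroup of finite index is injective on cohomology. If $W$ is $a$-small, it follows that $\H^1(X,\vv)\to\H^1(\tilde{W},\vv)$ has rank at most $a\rk\vv$.

Say that a collection of subvarieties covers $X$ if their union is not contained in a countable union of proper closed subvarieties.

\begin{lemma}\label{chains}
If a smooth projective variety $X$ of dimension $n$ is covered by $a$-small subvarieties of positive dimension, then it has a fibration whose general fibres have positive dimension and are $2^{n-1}a$-small.
\end{lemma}
\begin{proof}
Let $e\ge1$ be the largest integer for which $X$ is covered by $2^{e-1}a$-small subvarieties of dimension $e$. The subvarieties of $X$ are parametrised by countably many smooth locally closed subvarieties of the Chow variety, over each of which there is a simultaneous resolution. The conjugacy class of $\Pi_W$ is constant on each of these. We thus have a smooth projective morphism $p:\cU\to S$ and a dominant morphism $u:\cU\to X$, such that the fibres of $p$ are resolutions of pairwise distinct $2^{e-1}a$-small subvarieties $W_s$ of dimension $e$. It suffices to show that $u$ is birational, since $p\circ u^{-1}$ is then the required fibration.

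Suppose that it is not. Since $(p,u)$ is birational onto its image, there is a dense open subset of $X$ whose points each lie on at least two of the $W_s$. Take any $W_s$ meeting this subset. We may then find a smooth locally closed subvariety $S'\subset\cU\setminus p^{-1}(s)$ which $u$ maps dominantly to the smooth locus of $W_s$. Set $\cU':=\cU\by_SS'$, and let $W'$ be the closure of its image under $\cU'\to\cU\to X$. This is irreducible, and contains both $W_s$ and another member of the family, so $\dim W'>e$.

The map $\cU'\to S'$ is a fibre bundle with a tautological section, on which $u$ takes values in the smooth locus of $W_s$. The image of $\pi_1\cU'$ in $\pi_1X$ therefore has the form $\Lambda_1\Lambda_2$, where $\Lambda_1$ is a normal subgroup coming from the fibre and $\Lambda_2$ comes from the section. Each $\Lambda_i$ lies in a conjugate of $\Pi_{W_s}$. It thus has a finite index subgroup contained in some $H_i$ with $\dim\z^1(H_i,V)\le2^{e-1}a\dim V$ for all $V$.

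The group $H$ generated by $H_1$ and $H_2$ contains a finite index subgroup of $\Lambda_1\Lambda_2$. In turn, $\Lambda_1\Lambda_2$ has finite index in $\Pi_{W'}$, because $\cU'$ dominates $W'$. A cocycle on $H$ is determined by its restrictions to $H_1$ and $H_2$, so $W'$ is $2^ea$-small. As $s$ varies, the subvarieties $W'$ cover $X$, contradicting the choice of $e$.
\end{proof}

\begin{theorem}\label{main}
Let $X$ be a compact K\"ahler manifold of dimension $n\ge1$, and set $c_n:=2^n(6n\cdot n!)^{n+1}$. There is a fibration $X\dashrightarrow B$ with $\dim B<n$, whose general fibre $G$ has the property that for every complex local system $\vv$ on $X$,
$$
\rk\bigl(\H^1(X,\vv)\to\H^1(G,\vv)\bigr)\le c_n\bigl(1+\vol(X)^{1/n}\bigr)\rk\vv .
$$
If $\H^0(G,\vv)=0$, then
$$
h^1(X,\vv)\le c_n\bigl(1+\vol(X)^{1/n}\bigr)\rk\vv .
$$
This applies in particular whenever $\vv$ is irreducible and $\vv|_G$ is non-trivial.
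\end{theorem}
\begin{proof}
If $X$ is of general type, then it is projective. By Proposition \ref{cover}, it is covered by subvarieties of positive dimension which are $(a_n(1+\lambda)+1)$-small, the extra term accounting for coboundaries. The first inequality then follows from Lemma \ref{chains}.

If $X$ is not of general type, take the fibration to be Campana's core, whose general fibre $G$ is then special and of positive dimension. Finite \'etale covers of a special manifold have surjective Albanese maps, and complex linear representations of its fundamental group have virtually abelian image (\cite{Cam2}, \cite{CCE}). Let $V$ be the monodromy representation of $\vv|_G$, and let $\pi_1G$ act on $V\oplus\z^1(\pi_1G,V)$ by $g(w,z)=(gw+z(g),z)$. For some finite \'etale cover $G'$, the image of $\pi_1G'$ is free abelian, of rank at most $b_1(G')\le2n$. The restriction of any cocycle $z$ to $\pi_1G'$ factors through this image, so is determined by $2n$ of its values. Hence $h^1(G,\vv)\le2n\rk\vv$, which gives the first inequality in this case.

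Finally, let $N\subset\pi_1X$ be the image of $\pi_1G$, and $V$ the monodromy representation of $\vv$. The kernel of $\H^1(X,\vv)\to\H^1(G,\vv)$ is $\H^1(\pi_1X/N,V^N)$, which vanishes if $V^N=\H^0(G,\vv)$ does. Since $N$ is normal, $V^N$ is a subrepresentation, so it is $0$ or $V$ when $V$ is irreducible.
\end{proof}

\begin{examples}\label{sharp}
Let $C$ be a curve of genus $g\ge2$, and $\uu$ a local system on $C$.
\begin{enumerate}
\item Take $X=C^n$ and $\vv=\bigoplus_i\pr_i^*\uu$. A fibre of positive dimension dominates one of the factors, so for any fibration with $\dim B<n$, the restriction map has rank at least $(2g-2)\rk\uu$. Since $\vol(X)=n!(2g-2)^n$, this is at least $n^{-2}\vol(X)^{1/n}\rk\vv$.

\item Assume that $C$ has an automorphism $\phi$ generating a free action of a cyclic group of order $n$. Then $(x_1,\ldots,x_n)\mapsto(x_2,\ldots,x_n,\phi x_1)$ generates a free action of order $n^2$ on $C^n$; let $X$ be the quotient. Take $\uu$ to be very general of rank at least $2$, so it is irreducible, has faithful monodromy, and is not isomorphic to $(\phi^i)^*\uu$ for $0<i<n$. The direct image $\vv$ of $\pr_1^*\uu$ is then irreducible, and is non-trivial on the general fibre of every fibration with $\dim B<n$. It satisfies
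$$
h^1(X,\vv)=(2g-2)\rk\uu\ge n^{-3}\vol(X)^{1/n}\rk\vv .
$$
\end{enumerate}
Thus both inequalities of Theorem \ref{main} have the right order of growth, simultaneously in rank and volume.
\end{examples}

\section{Moduli, homotopy types and lattices}\label{apps}

\subsection{Moduli stacks and Shafarevich dimension}

Let $R$ be a real algebraic group with $R(\Cx)$ connected and simple, and let $\rho:\pi_1X\to R(\Cx)$ be Zariski-dense. The tangent spaces at $\rho$ of the de Rham and pluriharmonic moduli stacks of $R$-bundles are both given by $\H^1(X,\ad\rho)$ (\cite{GM}, \cite{Pri} \S 5). Since $\ad\rho$ is irreducible, Theorem \ref{main} has the following consequence.

\begin{corollary}\label{moduli}
Either $\ad\rho$ is trivial on the general fibre of the fibration in Theorem \ref{main}, or these tangent spaces have complex dimension at most $c_n(1+\vol(X)^{1/n})\dim R$.
\end{corollary}

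We can also say something about local systems which do come from lower dimensions. By \cite{Cam1} and \cite{Kol1}, a local system $\vv$ determines a fibration of $X$ which contracts a subvariety through a very general point if and only if $\vv$ has finite monodromy on its resolution. The dimension of the base is the Shafarevich dimension of $\vv$.

\begin{corollary}\label{shaf}
There is a constant $c'_n$ such that if $X$ is a smooth projective $n$-fold with $K_X$ nef and big, and $\vv$ is irreducible of Shafarevich dimension $d\ge1$, then
$$
h^1(X,\vv)\le c'_n\,(K_X^n)^{1/d}\rk\vv .
$$
\end{corollary}
\begin{proof}
By \cite{Kol2}, $|mK_X|$ is base point free for some $m$ depending only on $n$. Let $W$ be the intersection of $n-d$ very general members. It is smooth and connected, and $\pi_1W\to\pi_1X$ is surjective (\cite{FL} \S 1). Thus $\vv|_W$ is irreducible, and $h^1(X,\vv)\le h^1(W,\vv)$.

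The fibration determined by $\vv$ is generically finite on $W$. Hence $\vv$ is non-trivial on the general fibre of any fibration of $W$ with base of dimension less than $d$. We may therefore apply Theorem \ref{main} to $W$, noting that
$$
\vol(W)=(1+(n-d)m)^dm^{n-d}K_X^n
$$
and $K_X^n\ge1$.
\end{proof}

\subsection{Surfaces and ball quotients}

\begin{corollary}\label{surf}
Let $X$ be a compact K\"ahler surface with topological Euler characteristic $e$, and let $V$ be an irreducible complex representation of $\pi_1X$. If
$$
\dim\H^1(\pi_1X,V)>c_2\bigl(1+\sqrt{3\max(e,0)}\,\bigr)\dim V,
$$
then $V$ factors through a surjection of $\pi_1X$ onto the fundamental group of a compact orbifold curve.
\end{corollary}
\begin{proof}
The Bogomolov--Miyaoka--Yau inequality for the minimal model gives $\vol(X)\le3\max(e,0)$. By Theorem \ref{main}, the base $B$ cannot be a point, and $V$ is trivial on the general fibre. The quotient of $\pi_1X$ by the image of $\pi_1G$ is the orbifold fundamental group of the curve $B$.
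\end{proof}

Both the hypothesis and the conclusion of Corollary \ref{surf} depend only on the homotopy type of $X$.

\begin{corollary}\label{ball}
Let $\Gamma\subset\SU(n,1)$ be a torsion-free cocompact lattice, with associated ball quotient $X$. Let $V$ be a non-trivial irreducible finite-dimensional complex representation of $\SU(n,1)$, and $U$ a finite-dimensional unitary representation of $\Gamma$. Then
$$
\dim\H^1(\Gamma,V\ten U)\le c_n\bigl(1+(K_X^n)^{1/n}\bigr)\dim V\dim U .
$$
\end{corollary}
\begin{proof}
The ball has no compact subvarieties of positive dimension, so the image $N$ of $\pi_1G$ in $\Gamma$ is infinite. It is normal, hence Zariski-dense by Borel's density theorem. Thus $N$ acts irreducibly on $V$. This action is unbounded, since $N$ is discrete, so there are no non-zero $N$-equivariant maps $U^{\vee}\to V$. Hence $(V\ten U)^N=0$, and Theorem \ref{main} applies.
\end{proof}

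\begin{remarks}
\begin{enumerate}
\item In Corollary \ref{ball}, $K_X^n$ is proportional to the covolume of $\Gamma$. The exponent $1/n$ is the one predicted in \cite{SX} for first Betti numbers of congruence subgroups. For such subgroups, automorphic methods can give smaller exponents (\cite{Mar}). Corollary \ref{ball} requires neither arithmeticity nor any condition on the injectivity radius.

\item For $\vv=\Cx$, the kernel of restriction to $G$ is $\H^1(B,\Cx)$. Theorem \ref{main} thus bounds the relative irregularity $q(X)-q(B)$ by $\frac12c_n(1+\vol(X)^{1/n})$.

\item The constants are far from optimal, and we prove nothing about $\H^p$ for $1<p<n$. For $p=1$, the vanishing of $\H^0(Z,\ww^{\vee})$ makes every class in $\H^2(Z,\ww)$ primitive. In higher degrees, the exceptional divisors of $Z$ contribute non-primitive classes, which our argument does not control.
\end{enumerate}
\end{remarks}

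\end{document}
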